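# Oblivious Kernel Sketching without the Degree or the Radius

Claude

*Autonomous unpublished manuscript*

**Abstract.** The known oblivious sketches that spectrally approximate the degree-$c$ polynomial kernel cost $\mathrm{poly}(c)$ per point. We reduce this dependence to $\mathrm{polylog}(c)$. For statistical dimension $s$, our sketch has $\tilde O(s/\varepsilon^2)$ features and is evaluated in time $\tilde O(d+s/\varepsilon^2)$. For constant accuracy and failure probability the time is $\tilde O(\mathrm{nnz}(x)+s)$. The same bounds follow for the Gaussian, Laplace, Matérn, rational quadratic, arc-cosine and neural tangent kernels, in every dimension. For the radial kernels we assume nothing about the radius of the data. The algorithm is repeated squaring with a renormalization after each sketch. Its analysis rests on the fact that a normalized random projection to $\tilde O(s/\varepsilon^2)$ dimensions preserves a high-degree polynomial kernel matrix spectrally, however large the degree.

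## 1. Introduction

Let $k$ be a positive semidefinite (PSD) kernel on $\mathbb R^d$, and let $K=(k(x_i,x_j))$ be its matrix on $n$ points. The *statistical dimension* at ridge $\lambda>0$ is $s_\lambda(K)=\operatorname{tr}K(K+\lambda I)^{-1}$. We want a random map $\varphi:\mathbb R^d\to\mathbb R^m$, drawn without seeing the data, such that $\tilde K=(\langle\varphi(x_i),\varphi(x_j)\rangle)$ satisfies

$$(1-\varepsilon)(K+\lambda I)\preceq\tilde K+\lambda I\preceq(1+\varepsilon)(K+\lambda I).\tag{1}$$

This is the standard guarantee under which $\tilde K$ can replace $K$, for example in kernel ridge regression [AKM+17].

Fix $n$, parameters $s,\kappa\ge1$, and $\varepsilon,\delta\in(0,\frac12)$. Call $\varphi$ an **oblivious embedding** for $k$ if (1) holds with probability at least $1-\delta$ for every fixed $\lambda$ and $x_1,\dots,x_n$ with

$$s_\lambda(K)\le s\qquad\text{and}\qquad\max_jK_{jj}\le\kappa\lambda .$$

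The notation $\tilde O$ hides a fixed power of $\log(ndc\kappa/\varepsilon\delta)$, where $c$ is the degree if there is one. Running time counts real arithmetic operations, including square roots and rounding, needed to evaluate $\varphi$ once it has been drawn.

### Previous results

For the polynomial kernel $\langle x,y\rangle^c$, the bounds are as follows, with constant $\delta$ and logarithms omitted. The first two rows were stated for subspace dimension $s$.

| Source | Features $m$ | Time per point |
|---|---|---|
| TensorSketch [PP13, ANW14] | $3^cs^2/\varepsilon^2$ | $c(\mathrm{nnz}(x)+m)$ |
| Ahle and Knudsen [AK19], fast version | $cs^2/\varepsilon^2$ | $c(d+m)$ |
| Ahle et al. [AKK+20] | $c^4s/\varepsilon^2$ | $c^5(\mathrm{nnz}(x)+s)/\varepsilon^2$ |
| Song et al. [SWYZ21] | $c^2n/\varepsilon^2$ | $d+c^2n/\varepsilon^2$ |
| **This paper** | $s/\varepsilon^2$ | $\min\{d,\mathrm{nnz}(x)/\varepsilon\}+s/\varepsilon^2$ |

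The number of features can be reduced by a further sketch, so time is the decisive column. Data-dependent sampling [WZ20, WZ22] and recent Khatri–Rao and tensor-train sketches [BM26, CDF26, CEMT26] also cost at least a polynomial in $c$.

A main reason to study high degrees is to approximate other kernels. For the Gaussian kernel on data of radius $R$, [AKK+20] obtains time $\tilde O(R^{12}(\mathrm{nnz}(x)+s)/\varepsilon^2)$. The modified Fourier features of [AKM+17] have bounds exponential in $d$. Erdélyi, Musco and Musco [EMM20] remove the radius assumption for $d=1$, with time $\tilde O(s^{3.5}/\varepsilon^4)$. Near-linear time without a radius assumption is known for the weaker goal of approximating individual entries [MSW26]. For the neural tangent kernel, Taylor expansion needs degree polynomial in $n/\lambda$ [SWYZ21].

In contrast, the data-dependent Nyström method handles every kernel with $\tilde O(s)$ features, using $\tilde O(s)$ kernel evaluations and $\tilde O(s^2)$ further operations per point [MM17]. Whether oblivious methods can match it was raised in [AKM+17, AKK+20] and called a major open question in [EMM20].

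### New results

**Theorem 1.** For every integer $c\ge1$, the kernel $\langle x,y\rangle^c$ has oblivious embeddings with $m=\tilde O(s/\varepsilon^2)$ and either of the evaluation times

$$\text{(a)}\quad\tilde O\Big(d+\frac s{\varepsilon^2}\Big),\qquad\qquad\text{(b)}\quad\tilde O\Big(\frac{\mathrm{nnz}(x)}\varepsilon+\frac s{\varepsilon^2\delta}\Big).$$

**Theorem 2.** The same bounds hold for the following kernels, with constants depending on $C,a>0$ and $p$.

* **Radial kernels** $f(\|x-y\|^2)$, where $f(u)=\int_0^\infty e^{-tu}\,d\mu(t)$ for a probability measure $\mu$, and $1-f(u)\le Cu^a$ and $f(u)\le Cu^{-a}$ for all $u>0$.
* **Dot-product kernels** $\|x\|^p\|y\|^pf\big(\frac{\langle x,y\rangle}{\|x\|\|y\|}\big)$ on nonzero vectors, where $p\ge0$ is an integer, $f$ is a power series with nonnegative coefficients, $f(1)=1$, and $1-f(u)\le C(1-u)^a$ on $[0,1]$.

The first class contains the Gaussian, Laplace ($e^{-\|x-y\|_2}$), Matérn and rational quadratic kernels. Any bandwidth is allowed, by rescaling the data. The second class contains, up to scaling, the arc-cosine kernels and the ReLU neural tangent kernel of any fixed depth. By Schoenberg's theorems [Sch], the two representations cover all continuous normalized radial kernels, and all such dot-product kernels on spheres, that are PSD in every dimension. Only the growth conditions are extra.

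For constant $\varepsilon$ and $\delta$, the time in (b) is within polylogarithmic factors of reading the input and writing $s$ features. That many features are needed in the worst case, for instance when $K$ is a large multiple of $I_s$. Thus for these kernels oblivious embeddings match the Nyström dimension and are faster. The dimension $s/\varepsilon^2$ also matches the lower bound for linear oblivious subspace embeddings [NN14].

Our map is not linear in $x^{\otimes c}$, so it does not sketch arbitrary tensors as [AK19, AKK+20] do. It needs a positive ridge, which enters through $\log\kappa$. Bound (b) pays $1/\delta$, while (a) pays only $\mathrm{polylog}(1/\delta)$. We have not optimized the logarithmic factors.

### The idea

Repeated squaring [SWYZ21] uses only $O(\log c)$ sketches. However, a norm error of $m^{-1/2}$ in the first sketch is raised to the power $c$, which forces $m\gtrsim c^2$. We remove this error by rescaling each sketched vector to unit length. The difficulty is that rescaling is nonlinear, so it may destroy the cancellations responsible for the small eigenvalues of $K$.

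We show that it does not, once the degree exceeds a polylogarithm. Half of the tensor factors are used to split $K$ into PSD pieces supported on small caps (Section 4). The other half make the local coordinates of each cap bounded multipliers of its piece. The effect of rescaling is then controlled by a Hilbert–Schmidt norm of size $\tilde O(\sqrt{s/m})$ (Section 5).

Several tools are borrowed. Lemma 3 is a nonlinear counterpart of the stable-rank reduction of [CNW16]. It uses column selection, as does [EMM20], through a determinantal identity (see [DKM20]). Lemma 4 combines ball growing (see [LS93]) with the idea of locating a quantum state by measuring a few copies [HKP20]. Multiplier norms are standard in the theory of reproducing kernels [AM02]. Our degree-two sketch is a variant of the fast tensor transform of [AK19].

## 2. Preliminaries

Throughout, $N$ exceeds a large absolute constant and $\ell=\ln N$. There are $n\le N$ points, and all dimensions are $N^{O(1)}$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $e^{-\Omega(\ell^2)}$, with a uniform constant. An intersection of $N^{O(1)}$ such events holds w.o.p.

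Write $\circ$ for the entrywise product, $A_J$ for a principal submatrix, and $\|X\|_M=\|M^{-1/2}XM^{-1/2}\|$ for $M\succ0$. By the Schur product theorem, entrywise multiplication by a PSD matrix preserves the order $\preceq$. Put

$$s(A)=s_1(A),\qquad r(s)=\lceil24s+2\ell^2\rceil .$$

On PSD matrices, $s(\cdot)$ is monotone, subadditive, and at most both the rank and the trace. It satisfies $s(tA)\le t\,s(A)$ for $t\ge1$, and $s(\Phi^\top\Phi)=s(\Phi\Phi^\top)$. Consequently:

* $s(A_J)\le s(A)$;
* $s(A)\le\sum_\alpha s(A_{C_\alpha})$ if the sets $C_\alpha$ cover $[n]$;
* $s(DAD)\le2s(A)$ if $D$ is diagonal with $D^2\preceq2I$.

**Definition.** Let $s\ge1$ and $0<\eta<\frac12$. A random matrix $S$, with error $E=S^\top S-I$, is an *$(s,\eta,\delta)$-sketch* if it has the following two properties.

**(A)** For each fixed subspace of dimension at most $r(s)+1$, w.o.p. $|v^\top Ev|\le\eta\|v\|^2$ for all $v$ in it.

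**(B)** For each fixed family of at most $N^4$ matrices $Q_t$, except with probability $\delta+e^{-\Omega(\ell^2)}$,
$$\sum_t\langle E,Q_t\rangle^2\le\frac{\eta^2}s\sum_t\|Q_t\|_F^2 .$$

Section 6 constructs fast sketches with these properties.

## 3. Small subsets suffice

**Lemma 3.** Let $A\succeq I/N$ have diagonal entries at most $2N$, with $s(A)\le s$. Let $\eta\le1$, and let $\Delta$ be a random symmetric matrix. Suppose that for each fixed $J$ with $|J|\le r(s)$, w.o.p. $\|\Delta_J\|_{A_J}\le\eta$. Then w.o.p.

1. $\|\Delta\|_{A+I}\le2\eta$, and
2. if $A+\Delta\succeq0$, then $s(A+\Delta)\le4s(A)$.

*Proof.* Write $A$ as the Gram matrix of $v_1,\dots,v_n$. For $\Lambda\subseteq[n]$, let $\rho_j$ be the squared distance from $v_j$ to $\operatorname{span}(v_i:i\in\Lambda)$. For $j\notin\Lambda$ we have $\rho_j\det A_\Lambda=\det A_{\Lambda\cup\{j\}}$. If $\Lambda$ is drawn with probability $\det A_\Lambda/\det(I+A)$, it follows that

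$$\mathbb E\sum_j\rho_j=\mathbb E|\Lambda|=\frac d{dt}\ln\det(I+tA)\Big|_{t=1}=s(A).$$

Fix $\Lambda$ with $|\Lambda|+\sum_j\rho_j\le2s(A)$.

Let $\Pi$ be the $A$-orthogonal projection of $\mathbb R^n$ onto the vectors supported on $\Lambda$. For $j\notin\Lambda$, let $b_j$ be independent Bernoulli variables with means $p_j=\min(1,\rho_j)>0$. For $u\in\mathbb R^n$ set

$$\hat u=\Pi u+\sum_{j\notin\Lambda}\frac{b_j}{p_j}u_j(I-\Pi)e_j .$$

Then $\mathbb E\hat u=u$, and

$$\mathbb E\,\hat u^\top A\hat u=u^\top Au+\sum_{j\notin\Lambda}u_j^2(p_j^{-1}-1)\rho_j\le u^\top(A+I)u .$$

Let $\hat u'$ be an independent copy. Both vectors are supported on $J=\Lambda\cup\{j:b_j+b_j'>0\}$, which does not depend on $u$. Put $\theta_J=\|\Delta_J\|_{A_J}$. For fixed $\Delta$, Cauchy–Schwarz and independence give

$$|u^\top\Delta u|=|\mathbb E\,\hat u^\top\Delta\hat u'|\le(\mathbb E_J\theta_J^2)^{1/2}\,u^\top(A+I)u .$$

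Since $\mathbb E|J|\le4s$, Chernoff's bound gives $|J|\le r(s)$ w.o.p. By Fubini and Markov, w.o.p. over $\Delta$ we have $\Pr_J(\theta_J>\eta)\le N^{-7}$. The hypothesis for pairs gives $|\Delta_{ij}|\le2N\eta$ for all $i,j$ w.o.p., and then $\theta_J\le2N^3\eta$ for every $J$. Thus $\mathbb E_J\theta_J^2\le4\eta^2$, proving part 1.

W.o.p., $A+\Delta\preceq2A$ on each set $\Lambda\cup\{j\}$. If $A+\Delta$ is a Gram matrix, its squared distances to the span indexed by $\Lambda$ are therefore at most $2\rho_j$. So it is a PSD matrix of rank at most $|\Lambda|$ plus a PSD matrix of trace at most $2\sum_j\rho_j$. This proves part 2. ∎

## 4. Splitting a kernel into local pieces

Let $x_1,\dots,x_n$ be unit vectors with Gram matrix $G$, and let $c\ge\ell^4$ be an integer. We use the pseudometric

$$\operatorname{dist}(i,j)=\sqrt{1-G_{ij}^2}=\|x_ix_i^\top-x_jx_j^\top\|_F/\sqrt2 .$$

Call $i,j$ *far* if $c\operatorname{dist}(i,j)^2\ge40\ell$. In that case $|G_{ij}|^c\le N^{-20}$.

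**Lemma 4.** There are an integer $c_0\le c/2$, at most $n$ *clusters* $C_\alpha$ covering $[n]$, and PSD matrices $\Xi_\alpha$ supported on $C_\alpha\times C_\alpha$, such that:

1. Each cluster has a unit *center* $e$ with $1-\langle x_j,e\rangle^2=O(\ell^3/c)$ for all its members $j$.
2. $\Xi_\alpha\preceq(G^{\circ c_0})_{C_\alpha}$, and every entry of $G^{\circ c_0}-\sum_\alpha\Xi_\alpha$ has absolute value at most $N^{-10}$.
3. Indices that share no cluster are far. The clusters can be given $O(\ell)$ colors so that indices in different clusters of the same color are far.

*Proof.* Let $k=\lceil C_1\ell\rceil$ for a large constant $C_1\ge20$. Put $b=\lfloor c/(2k)\rfloor$, $c_0=kb$ and $\rho=b^{-1/2}$. Then $\rho^2=O(\ell/c)$, and indices at distance greater than $\rho$ are far.

*The clusters.* We partition $[n]$ into *cores* in phases. At the start of a phase, all unassigned indices are active. Pick an active index. Take the least integer $a\ge0$ such that its ball of radius $3\rho(a+1)$ contains at most twice as many active indices as its ball of radius $3\rho a$. Then $a\le\log_2n$. Make the active part of the inner ball a core, deactivate the outer ball, and repeat until nothing is active.

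Each phase assigns at least half of the unassigned indices, and its cores are more than $3\rho$ apart. Let $C_\alpha$ be the closed $\rho$-neighborhood of core $\alpha$, colored by its phase. Parts 1 and 3 follow.

*The matrices.* Let $g^1,\dots,g^k$ be independent centered Gaussian vectors with covariance $G^{\circ b}$. Define

$$\psi_j=\prod_{t=1}^kg_j^t,\qquad Y_i=\sum_{t=1}^k(g_i^t)^2,\qquad i^*=\arg\max_iY_i,$$

breaking ties by index. Then $\mathbb E\psi\psi^\top=G^{\circ c_0}$.

Fix $j$, and consider the probability measure with density $\psi_j^2$. Under it the $g^t$ remain independent, and $(g_i^t)^2$ has mean $1+2G_{ij}^{2b}$. This mean equals $3$ for $i=j$ and is less than $2$ if $\operatorname{dist}(i,j)>\rho$. These variables are uniformly subexponential, because $\mathbb E[(g_j^t)^2\exp((g_i^t)^2/8)]=O(1)$ by Cauchy–Schwarz. Apply Bernstein's inequality at the threshold $5k/2$ to $Y_j$ and to each such $Y_i$. For large $C_1$ this gives

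$$\mathbb E\big[\psi_j^2\,\mathbf 1\{\operatorname{dist}(i^*,j)>\rho\}\big]\le n\exp(-\Omega(k))\le N^{-30}.$$

Let $\alpha^*$ index the core containing $i^*$. Obtain $\psi'$ from $\psi$ by zeroing the coordinates outside $C_{\alpha^*}$, and set

$$\Xi_\alpha=\mathbb E[\mathbf 1\{\alpha^*=\alpha\}\,\psi'\psi'^\top].$$

Then $0\preceq\Xi_\alpha\preceq(G^{\circ c_0})_{C_\alpha}$. Also $\mathbb E(\psi_j-\psi_j')^2\le N^{-30}$. By Cauchy–Schwarz, the entries of $\mathbb E\psi\psi^\top-\mathbb E\psi'\psi'^\top$ are at most $2N^{-15}$ in absolute value. ∎

On a cluster with center $e$ we use the coordinates

$$x_j=\pm\frac{u_j}{\|u_j\|},\qquad u_j=e+\frac{z_j}{\sqrt c},\qquad z_j\perp e.\tag{2}$$

By part 1, $\|z_j\|^2\le R$ for a common bound $R=\Theta(\ell^3)$. Let $Z$ be the Gram matrix of the $z_j$, and put $L=4\lceil6R\rceil$. Thus $L=\Theta(\ell^3)$ and $L\le c/4$.

**Lemma 5.** On a cluster, let $A=\Xi\circ G^{\circ q}+I/N$, where $q\in[c/2,c]$ is an integer and $\Xi\succeq0$ has diagonal entries at most $N$. Then

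$$Z\circ A\preceq LA.\tag{3}$$

*Proof.* Absorb the factors $(\pm\|u_j\|^{-1})^q$ into $\Xi$, obtaining $\Xi'\succeq0$ with diagonal entries at most $N$. Then

$$\Xi\circ G^{\circ q}=\sum_ia_i\,\Xi'\circ Z^{\circ i},\qquad a_i=\binom qic^{-i}\le\frac1{i!}.$$

Multiply entrywise by $Z$. For $i<L/4$ we have $a_i/a_{i+1}=c(i+1)/(q-i)\le L$, so these terms sum to at most $L\,\Xi\circ G^{\circ q}$. The remaining terms are PSD, with total trace at most

$$N^2R\sum_{i\ge L/4}\frac{R^i}{i!}\le2N^2R\,2^{-L/4}\le\frac1N .$$

Finally $Z\circ I\preceq RI$ and $R+1\le L$. ∎

## 5. Normalized sketches preserve high-degree kernels

**Theorem 6.** Let $x_1,\dots,x_n$ be unit vectors with Gram matrix $G$, and let $c\ge\ell^4$ be an integer. Let $B\succeq0$ have diagonal entries at most $N$. Suppose that $K=B\circ G^{\circ c}$ has $s(K)\le s$, where $s\ge1$.

Let $S$ be an $(\ell^2s,\eta,\delta)$-sketch with $1/N\le\eta\le\ell^{-5}$. Put $y_j=Sx_j/\|Sx_j\|$ and $K'_{ij}=B_{ij}\langle y_i,y_j\rangle^c$. Then, except with probability $\delta+e^{-\Omega(\ell^2)}$,

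$$\|K'-K\|_{K+I}=O(\ell^4\eta)\qquad\text{and}\qquad s(K')=O(\ell s).$$

There is no upper bound on $c$ in this theorem. All denominators below are nonzero w.o.p. Elsewhere the quantities involved may be defined arbitrarily.

### 5.1 Multiplier norms

Let $f=(f_j)_{j\le n}$ be a family of scalars or Euclidean vectors, with Gram matrix $G_f$. Operations on families are taken index by index. For $M\succ0$, let $|f|_M$ be the least $t\ge0$ with

$$G_f\circ M\preceq t^2M .$$

For an $n\times n$ matrix $F$, let $\|F\|_M^\circ$ be the operator norm of $X\mapsto F\circ X$ with respect to $\|\cdot\|_M$.

Let $D_a^f$ be the diagonal matrix of the $a$-th coordinates of $f$. Since $G_f\circ M=\sum_aD_a^fMD_a^f$, the number $|f|_M$ is the norm of the block column $(M^{1/2}D_a^fM^{-1/2})_a$. Entrywise multiplication by $(\langle f_i,g_j\rangle)_{ij}$ is the map $X\mapsto\sum_aD_a^fXD_a^g$. Hence, for any linear map $T$,

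$$\big\|(\langle f_i,g_j\rangle)_{ij}\big\|_M^\circ\le|f|_M|g|_M,\qquad|f\otimes g|_M\le|f|_M|g|_M,\qquad|Tf|_M\le\|T\|\,|f|_M.\tag{4}$$

The norm $\|\cdot\|_M^\circ$ on matrices and the norm $|\cdot|_M$ on scalar families are submultiplicative for entrywise products. They equal $1$ on the constant $1$. They also dominate every entry, because the entries are eigenvalues of the corresponding operators. So entrywise power series can be bounded term by term.

We also need a Hilbert–Schmidt version. For $A\succ0$ and $M=A+I$, put

$$[f]^2=\operatorname{tr}\big((G_f\circ A)M^{-1}\big)=\sum_a\|A^{1/2}D_a^fM^{-1/2}\|_F^2 .$$

This is a norm, and

$$[1]^2=s(A),\qquad[f\otimes g]\le|f|_A\,[g],\qquad[\langle f,g\rangle]\le[f]\,|g|_M.\tag{5}$$

The first inequality is the Schur product theorem. For the second, note that

$$A^{1/2}D^{\langle f,g\rangle}M^{-1/2}=\sum_a(A^{1/2}D_a^fM^{-1/2})(M^{1/2}D_a^gM^{-1/2})$$

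is a block row of Frobenius norm $[f]$ times a block column of operator norm $|g|_M$.

Finally, for scalar $f$ we have $D^fMD^f=D^fAD^f+(D^f)^2$ and $M\succeq I$. Therefore

$$|f|_M^2\le[f]^2+\max_jf_j^2.\tag{6}$$

### 5.2 One cluster

For $i,j$ in a common cluster, define

$$W_{ij}=\big(\langle y_i,y_j\rangle/\langle x_i,x_j\rangle\big)^c .$$

The denominator is nonzero because $|Z_{ij}|\le L\le c/4$.

**Lemma 7.** Let $A$ be as in Lemma 5. Let $S$ satisfy (A) with a parameter $s\ge s(A)$ and $\eta\le\ell^{-5}$. There are at most $2n^2$ deterministic matrices $Q_t$, with $\sum_t\|Q_t\|_F^2\le26L^2s(A)$, for which the following implication holds w.o.p.

If $\sum_t\langle E,Q_t\rangle^2\le L^2\eta^2$, then

$$\|A\circ W-A\|_{A+I}=O(L\eta),\qquad\max_{i,j}|W_{ij}|\le2,$$

and $s(A\circ W)\le8s(A)$ provided $A\circ W\succeq0$.

*Proof.* Put $M=A+I$. By (3) and $\|z_j\|^2\le L$, both $|z|_A$ and $|z|_M$ are at most $\sqrt L$. Note that $L\eta=O(\ell^{-2})$ is small. The signs in (2) cancel in $W$, so take them to be positive. Define

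$$a=\|Se\|^2,\qquad\beta_j=e^\top Ez_j=\langle Se,Sz_j\rangle,\qquad\gamma_j=\sqrt a+\frac{\beta_j}{\sqrt{ac}},\qquad F_{ij}=z_i^\top Ez_j .$$

Expanding the inner product gives

$$\langle Su_i,Su_j\rangle=\gamma_i\gamma_j(1+Z_{ij}'/c),\qquad\text{where}\quad Z_{ij}'=\frac{Z_{ij}+F_{ij}-\beta_i\beta_j/a}{\gamma_i\gamma_j}.$$

It follows that

$$W_{ij}=\nu_i\nu_jV_{ij},\qquad V_{ij}=\Big(\frac{1+Z_{ij}'/c}{1+Z_{ij}/c}\Big)^c,\qquad\nu_j=\Big(\frac{\gamma_j}{\|Sx_j\|}\Big)^c.\tag{7}$$

*Step 1: the factor $V$.* Fix $J$ with $|J|\le r(s)$, and take all multiplier norms with respect to $A_J$. Inequality (3) passes to principal submatrices, so $|z|\le\sqrt L$. W.o.p. the compression of $E$ to $\operatorname{span}(e,z_j:j\in J)$ has norm at most $\eta$. By (4),

$$|a-1|\le\eta,\qquad|\beta|\le\eta\sqrt L,\qquad\|F\|^\circ\le\eta L .$$

Since $L\le c$, this gives $|\gamma^{-1}-1|=O(\eta)$. Hence $\|Z'-Z\|^\circ=O(L\eta)$, and both $\|Z\|^\circ$ and $\|Z'\|^\circ$ are at most $2L\le c/2$. The entrywise logarithm of $V$ is

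$$\ln V=\sum_{i\ge1}\frac{(-1)^{i-1}}{i\,c^{i-1}}\big(Z'^{\circ i}-Z^{\circ i}\big).$$

Its norm is at most $\sum_{i\ge1}(2L/c)^{i-1}\|Z'-Z\|^\circ=O(L\eta)$. So $\|V-1\|^\circ=O(L\eta)$, and therefore $\|(A\circ V-A)_J\|_{A_J}=O(L\eta)$.

Apply Lemma 3 to $\Delta=A\circ V-A$, and apply the preceding estimate to all pairs $J$. W.o.p.,

$$\|A\circ V-A\|_M=O(L\eta),\qquad\max_{i,j}|V_{ij}-1|=O(L\eta),\tag{8}$$

and $s(A\circ V)\le4s(A)$ if $A\circ V\succeq0$.

*Step 2: the factor $\nu$.* Since $x_j=u_j/\|u_j\|$,

$$(c+\|z_j\|^2)\,x_j^\top Ex_j=c\,u_j^\top Eu_j=c(a-1)+2\sqrt c\,\beta_j+F_{jj}.$$

Also $c(\gamma_j^2-1)=c(a-1)+2\sqrt c\,\beta_j+\beta_j^2/a$. On subtracting, the terms growing with $c$ on the right cancel:

$$c\big(\|Sx_j\|^2-\gamma_j^2\big)=h_j-\beta_j^2/a,$$

where

$$h_j=\langle E,P_j\rangle,\qquad P_j=z_jz_j^\top-\|z_j\|^2x_jx_j^\top .$$

Consequently

$$\nu=(1+f/c)^{-c/2},\qquad f=\gamma^{-2}(h-\beta^2/a).\tag{9}$$

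We bound $[P]$, viewing matrices as vectors. Write $\sigma=s(A)$. Then $P=z\otimes z-\omega\,u\otimes u$, with

$$\omega=\frac{\|z\|^2}{1+\|z\|^2/c}=\sum_{i\ge1}(-c)^{1-i}\langle z^{\otimes i},z^{\otimes i}\rangle .$$

By (4) and (5),

$$[\langle z^{\otimes i},z^{\otimes i}\rangle]\le[z^{\otimes i}]\,|z|_M^i\le L^i\sqrt\sigma,$$

so $[\omega]\le2L\sqrt\sigma$. The Gram matrix of $u$ has entries $1+Z_{ij}/c$, so $|u|_A^2\le2$. Using (5) again,

$$[P]\le L\sqrt\sigma+2[\omega]\le5L\sqrt\sigma,\qquad[ez^\top]\le\sqrt{L\sigma}.$$

Each entry of $A^{1/2}\operatorname{diag}(g)M^{-1/2}$ is a linear form $\sum_j\tau_{tj}g_j$ in $g$, where $t$ indexes the at most $n^2$ entries. Thus $[g]^2=\sum_t\|\sum_j\tau_{tj}g_j\|^2$ for scalar and vector families alike. Take as the matrices $Q_t$ all the sums $\sum_j\tau_{tj}P_j$ and $\sum_j\tau_{tj}ez_j^\top$. Then

$$\sum_t\|Q_t\|_F^2=[P]^2+[ez^\top]^2\le26L^2\sigma,\qquad\sum_t\langle E,Q_t\rangle^2=[h]^2+[\beta]^2 .$$

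Suppose the last sum is at most $L^2\eta^2$. Property (A) on the planes $\operatorname{span}(e,z_j)$ gives $|h_j|,|\beta_j|\le2L\eta$ for all $j$ w.o.p. By (6), $|h|_M$ and $|\beta|_M$ are $O(L\eta)$. Hence $|\gamma^{-1}|_M=O(1)$ and $|f|_M=O(L\eta)$. Expanding the logarithm and then the exponential in (9) gives

$$|\nu-1|_M=O(L\eta).$$

By (4), $\|\nu\nu^\top-1\|_M^\circ=O(L\eta)$. Together with (7) and (8), this proves the first two conclusions. For the last, $A\circ W=D^\nu(A\circ V)D^\nu$ with $0<\nu_j^2\le2$. So $A\circ W\succeq0$ implies $A\circ V\succeq0$, and $s(A\circ W)\le2s(A\circ V)\le8s(A)$. ∎

### 5.3 Proof of Theorem 6

Apply Lemma 4, and put $K_\alpha=B\circ\Xi_\alpha\circ G^{\circ(c-c_0)}$. Then $0\preceq K_\alpha\preceq K_{C_\alpha}$, and the entries of $K-\sum_\alpha K_\alpha$ are at most $N^{-9}$ in absolute value.

Clusters of one color are disjoint and mutually far. On their union, $K$ therefore differs from $\bigoplus K_{C_\alpha}$ by at most $N^{-18}$ in operator norm. So $\sum s(K_{C_\alpha}+I/N)\le s+2$ within each color.

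For each cluster, apply Lemma 7 to both $A=K_\alpha+I/N$ and $A=K_{C_\alpha}+I/N$. Both have the form required by Lemma 5. Over all these matrices, the sum of $s(A)$ is $O(\ell s)$, which is less than $\ell^2s$.

Now apply (B) once, to the union of all the families $Q_t$. Except with probability $\delta+e^{-\Omega(\ell^2)}$,

$$\sum_t\langle E,Q_t\rangle^2\le\frac{\eta^2}{\ell^2s}\cdot26L^2\cdot O(\ell s)\le L^2\eta^2 .$$

So the conclusions of Lemma 7 hold for all these matrices simultaneously. The matrix $W$ has unit diagonal, and each index lies in $O(\ell)$ clusters. Hence

$$\pm\sum_\alpha(K_\alpha\circ W-K_\alpha)\preceq O(L\eta)\sum_\alpha(K_\alpha+2I_{C_\alpha})\preceq O(\ell^4\eta)(K+I).$$

It remains to compare this sum with $K'-K$. If $i,j$ share a cluster, the two entries differ by at most $N^{-9}|W_{ij}-1|\le3N^{-9}$.

Otherwise $i,j$ are far, and the entry of the sum is zero. Comparing $2\times2$ Gram determinants by (A) gives, w.o.p.,

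$$1-\langle y_i,y_j\rangle^2\ge\Big(\frac{1-\eta}{1+\eta}\Big)^2\operatorname{dist}(i,j)^2\ge\frac{20\ell}c .$$

Thus $|K_{ij}'|$ and $|K_{ij}|$ are both at most $N^{-9}$. The total discrepancy has operator norm at most $3N^{-8}\le\eta$, which proves the spectral bound. Finally,

$$s(K')\le\sum_\alpha s(K_{C_\alpha}'+I/N)\le8\sum_\alpha s(K_{C_\alpha}+I/N)=O(\ell s).\qquad∎$$

## 6. Two fast sketches

We use four published results.

* **Hypercontractivity** [O'D14, Theorem 9.21]. A polynomial $X$ of degree $k$ in independent random signs satisfies $\|X\|_p\le(p-1)^{k/2}\|X\|_2$ for $p\ge2$. Taking $p=\ell^2$ gives $|X|=O(\ell^k\|X\|_2)$ w.o.p.

* **Bernstein's inequality for permutations** [MJC+14, Corollary 10.3]. Let $(A_{jk})_{j,k\le D}$ be symmetric $r\times r$ matrices with sum zero and norms at most $R$. Put $v^2=\frac1D\|\sum_{j,k}A_{jk}^2\|$. For a uniform permutation $\pi$,
$$\Pr\Big(\Big\|\sum_jA_{j\pi(j)}\Big\|\ge t\Big)\le2r\exp\Big(\frac{-t^2}{12v^2+4\sqrt2Rt}\Big).$$
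In particular, the norm is $O(\ell v+\ell^2R)$ w.o.p.

* **Sparse embeddings** [NN13, Coh16]. Let $S$ have independent columns, each with $t$ independent entries $\pm t^{-1/2}$ in uniformly random distinct positions. With $D=O(r\log(r/\xi)/\eta^2)$ rows and $t=O(\log(r/\xi)/\eta)$, it preserves squared norms on a fixed $r$-dimensional subspace to a factor $1\pm\eta$, with probability $1-\xi$.

* **The subsampled randomized Hadamard transform** (SRHT; see [BG13]). It gives the same guarantee on $\mathbb R^D$ with $m=O(\eta^{-2}(r+\log(D/\xi))\log(r/\xi))$ rows, in time $O(D\log D+m)$.

Let $D$ be a power of two and $H$ the orthogonal $D\times D$ Hadamard matrix. Let $D_1,D_2$ be random diagonal sign matrices and $\pi$ a uniform permutation, all independent. Define the linear map $T:\mathbb R^D\otimes\mathbb R^D\to\mathbb R^D$ by

$$T(x\otimes y)_j=\sqrt D\,(HD_1x)_j\,(HD_2y)_{\pi(j)}.$$

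It is evaluated on $x\otimes y$ in time $O(D\log D)$. Using every row of both factors exactly once is what gives property (B).

**Lemma 8.**

1. If $D\ge\ell^{11}s/\eta^2$, then $T$ is an $(s,\eta,0)$-sketch.
2. There is an $(s,\eta,\delta)$-sketch with $O(\ell^4s/(\eta^2\delta))$ rows and $O(\ell^2/\eta)$ nonzeros per column.

*Proof.* Let $\sigma_j$ and $\tau_k$ be the rows of $\sqrt DHD_1$ and $\sqrt DHD_2$. For each pair $j,k$, they are independent uniform sign vectors. Moreover $\sum_j\sigma_j\sigma_j^\top=\sum_k\tau_k\tau_k^\top=DI$. Row $j$ of $T$ is $D^{-1/2}\sigma_j\otimes\tau_{\pi(j)}$.

For (A), let $U$ have $r=O(\ell^2s)$ orthonormal columns, and put $w_{jk}=U^\top(\sigma_j\otimes\tau_k)$. By hypercontractivity, w.o.p. all $\|w_{jk}\|^2$ are at most some $R=O(\ell^4r)$, with $R\ge1$. Condition on such signs. The matrices $A_{jk}=w_{jk}w_{jk}^\top-I$ sum to zero, have norm at most $R$, and have $v^2\le RD$. Hence w.o.p.

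$$\|U^\top EU\|=\frac1D\Big\|\sum_jA_{j\pi(j)}\Big\|=O\big(\ell\sqrt{R/D}+\ell^2R/D\big)\le\eta .$$

For (B), the two identities for the row sums give

$$E=\frac1D\sum_j(\sigma_j\sigma_j^\top-I)\otimes(\tau_{\pi(j)}\tau_{\pi(j)}^\top-I).$$

Fix $Q$, and put $a_{jk}=\langle Q,(\sigma_j\sigma_j^\top-I)\otimes(\tau_k\tau_k^\top-I)\rangle$. These numbers sum to zero. Each is a multilinear polynomial of degree four in the signs. Its coefficients are signed sums of disjoint quadruples of entries of $Q$, so its $L^2$ norm is at most $2\|Q\|_F$. Thus w.o.p. all $|a_{jk}|=O(\ell^4\|Q\|_F)$. The scalar case of Bernstein's inequality gives, w.o.p.,

$$|\langle E,Q\rangle|=O(\ell^5D^{-1/2})\|Q\|_F\le\eta s^{-1/2}\|Q\|_F .$$

A union bound proves (B).

For part 2, take the sparse embedding for dimension $\lceil(r(s)+1)/\delta\rceil$ and $\xi=e^{-\ell^2}$, with $D\ge2s/(\eta^2\delta)$ rows. It satisfies (A). Its error $E$ has zero diagonal, and the entries above the diagonal are centered and uncorrelated, with variance $1/D$. Hence $\mathbb E\langle E,Q\rangle^2\le2\|Q\|_F^2/D$, and Markov's inequality proves (B). ∎

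## 7. Proof of Theorem 1

We may assume $s\le n$. For a large constant $C_2$, set

$$N=\Big(\frac{C_2\,ndc\kappa}{\varepsilon\delta}\Big)^2,\qquad\eta=\frac\varepsilon{\ell^6},\qquad r=r(s+1).$$

Let $D$ be the least power of two that is at least $\max(d,\ell^{13}r/\eta^2)$, and pad the inputs to $\mathbb R^D$. Each step below has its own independent copy of $T$, shared by all inputs. We read $0/\|0\|$ as $0$.

> **The map $\varphi(x)$.** Set $y=x/\|x\|$, $w=\|x\|^ce_1$ and $q=c$. While $q>0$:
>
> * If $q$ is odd, set $w\leftarrow T(w\otimes y)$ and $q\leftarrow q-1$.
> * Otherwise set $y\leftarrow T(y\otimes y)$ and $q\leftarrow q/2$. If the new $q$ is at least $\ell^4$, also set $y\leftarrow y/\|y\|$.
>
> Return the image of $w$ under an independent SRHT with parameters $r$, $\eta$ and $\xi=e^{-\ell^2}$.

There are $O(\log c)$ steps. The time is $\tilde O(D)=\tilde O(d+s/\varepsilon^2)$, and $m=\tilde O(s/\varepsilon^2)$. The map is positively homogeneous of degree $c$, so we may rescale the data to make $\lambda=1$. Zero inputs are mapped to zero and can be discarded.

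**Part (a).** Fix $J$ with $|J|\le r$. After $t$ steps, define

$$K^{(t)}=\big(\langle w_i,w_j\rangle\langle y_i,y_j\rangle^q\big)_{i,j\in J}.$$

Initially $K^{(0)}=K_J$. When the loop ends, $K^{(t)}$ is the Gram matrix of the $w_j$. We claim that, conditionally on the earlier steps having succeeded, each step changes $K^{(t)}+I/n$ by a spectral factor $1\pm O(\ell^4\eta)$ w.o.p.

In an odd step, (A) preserves the Gram matrix of the vectors $w_j\otimes y_j$ to a factor $1\pm\eta$. By the Schur product theorem, $K^{(t)}$ changes by the same factor. A squaring step without normalization likewise changes it by a factor $(1\pm\eta)^q$, with $q<\ell^4$. The final SRHT contributes $1\pm\eta$.

In a squaring step with normalization, all earlier squarings were normalized, so the vectors $y_j\otimes y_j$ have unit length. Apply Theorem 6 to these vectors, with the new exponent $q$ and with $B_{ij}=n\langle w_i,w_j\rangle$. The matrix in that theorem is $nK^{(t)}$. Its statistical dimension is at most $|J|\le r$. By induction, its diagonal entries are at most $2n\kappa+2\le N$. By Lemma 8, $T$ is an $(\ell^2r,\eta,0)$-sketch. The claim follows.

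Over $O(\ell)$ steps the accumulated error is $O(\ell^5\eta)\le\varepsilon/4$. Thus, with $A=K+I/n$,

$$\|(\tilde K-K)_J\|_{A_J}\le\varepsilon/4\qquad\text{w.o.p.}$$

Since $s(A)\le s+1$, Lemma 3 gives $\|\tilde K-K\|_{A+I}\le\varepsilon/2$ w.o.p. As $A+I\preceq2(K+I)$, this proves (1). The failure probability $e^{-\Omega(\ell^2)}$ is at most $\delta$.

**Part (b).** Let $S$ be the sparse $(\ell^2s,\eta,\delta/4)$-sketch of Lemma 8. First replace $x$ by

$$x'=\|x\|\,\frac{Sx}{\|Sx\|}\quad\text{if }c\ge\ell^4,\qquad\qquad x'=Sx\quad\text{if }c<\ell^4 .$$

The new dimension is $\tilde O(s/(\varepsilon^2\delta))$, and computing $x'$ fits the time bound. Let $K'$ be the kernel matrix of the new points. With probability at least $1-\delta/2$,

$$\|K'-K\|_{K+I}\le\varepsilon/4,\qquad s(K')=O(\ell s),\qquad\max_jK_{jj}'\le2\kappa .$$

For $c\ge\ell^4$, this is Theorem 6 with $B_{ij}=\|x_i\|^c\|x_j\|^c$. For $c<\ell^4$, property (A) and the Schur product theorem preserve each fixed $K_J$ with $|J|\le r$ to a factor $(1\pm\eta)^c$ w.o.p. The three bounds then follow from this and both parts of Lemma 3, with $A=K+I/n$.

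Now apply an independent map from part (a) to $x'$, with parameters $O(\ell s)$, $2\kappa$, $\varepsilon/2$ and $\delta/2$. ∎

## 8. Proof of Theorem 2

Put $\xi=\varepsilon/(10n^2\kappa)$. Suppose that a PSD matrix $K^*$ differs from $K$ by at most $\xi\kappa\lambda$ in each entry. Then $\|K^*-K\|\le\varepsilon\lambda/(10n)$. It follows that $s_\lambda(K^*)\le s+1$ and $\max_jK_{jj}^*\le2\kappa\lambda$. Moreover, (1) for $K^*$ with accuracy $\varepsilon/2$ implies (1) for $K$. We may therefore change a normalized kernel by $\xi$ on each pair of data points.

### 8.1 The Gaussian kernel

By rescaling, consider $e^{-\|x-y\|^2/2}$.

*Bounding the radius.* Put $\rho=\sqrt{2\ln(2/\xi)}$ and $P_0=24\rho n^2d/\delta$. Draw $P$ uniformly from $[P_0,2P_0]$, and reduce every coordinate modulo $P$ into $[-P/2,P/2)$. This operation is oblivious and preserves zeros.

For a fixed real $t$ with $|t|>\rho$, we claim that

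$$\Pr\big(\operatorname{dist}(t,\tfrac P2\mathbb Z)\le\rho\big)\le12\rho/P_0 .$$

Indeed, for an integer $k\ge1$, the condition $\big||t|-kP/2\big|\le\rho$ confines $P$ to an interval of length $4\rho/k$. It is possible only if $(|t|-\rho)/P_0\le k\le2(|t|+\rho)/P_0$. If such a $k$ exists, then $|t|\ge3\rho$, so the endpoints of this range have ratio at most $4$. The sum of $1/k$ over the range is then at most $3$, proving the claim.

With probability at least $1-\delta/2$, this event occurs for none of the coordinates or coordinate differences of absolute value greater than $\rho$. There are at most $n^2d$ of these. Consider a pair of data points.

* If they differ by more than $\rho$ in some coordinate, they still do after reduction. Both kernel values then lie in $[0,\xi/2]$.
* Otherwise, no odd multiple of $P/2$ separates corresponding coordinates, so their difference is unchanged.

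Thus each entry changes by at most $\xi/2$, and the new points have norm at most $R=P_0\sqrt d$.

*Passing to a polynomial kernel.* Let $\hat x$ be the unit vector in the direction of $(1,x/\sqrt c)$. For $c\ge2R^2$, expanding logarithms gives

$$\langle\hat x,\hat y\rangle^c=\frac{(1+\langle x,y\rangle/c)^c}{(1+\|x\|^2/c)^{c/2}(1+\|y\|^2/c)^{c/2}}=\exp\Big(-\frac{\|x-y\|^2}2+O(R^4/c)\Big).$$

A suitable integer $c=O(R^4/\xi)$ makes the error at most $\xi/2$. Since $\log c=O(\log(nd\kappa/\varepsilon\delta))$, Theorem 1 applied to $\hat x$ proves the Gaussian case.

### 8.2 Mixtures

We approximate each kernel to error $\xi$ by a nonnegative combination of $M=O(\log^2(1/\xi))$ Gaussians or monomials. The nodes and weights depend only on the kernel and $\xi$. They are part of the description of $\varphi$.

For a radial kernel, the growth conditions give

$$(1-e^{-1})\,\mu\{t>T\}\le1-f(1/T)\le CT^{-a},\qquad e^{-1}\mu\{t<1/T\}\le f(T)\le CT^{-a}.$$

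So, at a cost of $\xi/2$, we can restrict $\mu$ to $O(\log(1/\xi))$ dyadic intervals $[\tau,2\tau)$. For $t$ in such an interval and every $u\ge0$,

$$e^{-tu}=\sum_{i\ge0}\Big(1-\frac t{2\tau}\Big)^ie^{-2\tau u}\frac{(2\tau u)^i}{i!}.$$

The terms with $i>k$ sum to at most $2^{-k}$. Thus $e^{-tu}$ is within $2^{-k}$ of a polynomial of degree $k$ in $t$, uniformly in $u$.

By Carathéodory's theorem, the restriction of $\mu$ to the interval can be replaced by a nonnegative measure on at most $k+1$ points of its support, with the same moments of orders $0,\dots,k$. Taking $k=\lceil\log_2(4/\xi)\rceil$ gives total error at most $\xi$.

For a dot-product kernel with $f(u)=\sum_ca_cu^c$, we have

$$(1-e^{-1})\sum_{c>T}a_c\le1-f(1-1/T)\le CT^{-a}.$$

The constant term needs one exact feature. For $c\ge1$ and $u\ne0$, write $u^c=(\operatorname{sign}u)^ce^{-c\ln(1/|u|)}$. Apply the preceding argument separately to the even and the odd degrees. The selected nodes lie in the support, so they are integers of the correct parity. At $u=0$ all these terms vanish.

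In both cases we obtain $K^*=\sum_{i=1}^MK_i$ with $0\preceq K_i\preceq K^*$. Hence $s_{\lambda/M}(K_i)\le M(s+1)$. Embed each $K_i$ with ridge $\lambda/M$ and parameters $M(s+1)$, $2M\kappa$, $\varepsilon/2$ and $\delta/M$. The square roots of the weights, and the factors $\|x\|^p$, simply multiply the features, because the maps of Theorem 1 are positively homogeneous.

Concatenate the $M$ embeddings. Summing the inequalities

$$\pm(\tilde K_i-K_i)\preceq\frac\varepsilon2\Big(K_i+\frac\lambda MI\Big)$$

proves (1) for $K^*$ with accuracy $\varepsilon/2$. Since $M$ is polylogarithmic, the dimension and time bounds are unchanged. ∎
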